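\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\SL}{{\bf SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ret}{\operatorname{Ret}}
\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{lem}{Lemma}[section]

\begin{document}

\title[Rigidity for non-maximal diagonal subgroups]{Positive entropy rigidity for non-maximal diagonal subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a connected $\R$-diagonalizable group acting on an arithmetic quotient $G/\Gamma$ of a semisimple group. Assume that $G/\Gamma$ is compact or that $A$ contains a regular element. We prove that all the entropy of an ergodic $A$-invariant measure comes from a homogeneous part and from rank one parts. This was known for maximal tori and for forms of $\SL_2^k$. As an application, for almost every two-dimensional group of diagonal matrices, the points of $\SL(n,\R)/\SL(n,\Z)$ with bounded orbit form a set of Hausdorff dimension $n-1$.
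\end{abstract}
\maketitle

\section{Introduction}

\subsection{Orbit closures and invariant measures}

Let ${\bf G}$ be a connected semisimple linear algebraic group over $\Q$, let $G={\bf G}(\R)$, and let $\Gamma\subset{\bf G}(\Q)$ be an arithmetic lattice. We study the action on $G/\Gamma$ of a closed connected subgroup $A\subset G$ which is diagonalizable over $\R$. The model case is a subgroup of the group $D$ of positive diagonal matrices in $\SL(n,\R)$. Boldface letters denote algebraic groups, the corresponding italic letters their real points, and gothic letters their real Lie algebras. The identity component of a Lie group $N$ is written $N^0$.

Margulis \cite{mar} conjectured that $A$-orbit closures are homogeneous unless a one-parameter factor is present. Maucourant \cite{mau} disproved this, using proper subgroups of $D$ for $n\geq6$. Irregular orbits of $D$ itself were found later \cite{sha,ls}. These examples do not affect the companion conjecture for measures, due to Katok and Spatzier \cite{ks} and to Margulis. We state it informally and refer to \cite{mar,survey} for precise forms.

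\begin{conj}\label{conj}
Let $\mu$ be an ergodic $A$-invariant probability measure on $G/\Gamma$. Then one of the following holds:
\begin{itemize}
\item[(a)] $\mu$ is homogeneous, that is, it is the invariant measure on a closed orbit of a subgroup of $G$;
\item[(b)] $\mu$ is carried by a closed orbit of a subgroup containing $A$, and this orbit has an algebraic factor on which $A$ acts through a one-parameter group.
\end{itemize}
\end{conj}

Since Rudolph's theorem on the circle \cite{rud}, work on this question has concerned measures of positive entropy. Building on \cite{ks,ek,lin}, Einsiedler, Katok and Lindenstrauss \cite{ekl} classified them for the full group $D$ acting on $\SL(n,\R)/\SL(n,\Z)$. They deduced that the bounded $D$-orbits form a set of Hausdorff dimension $n-1$. Einsiedler and Lindenstrauss extended the classification to maximal split tori of semisimple groups and of their normal subgroups \cite{eltori}. They also treated joinings \cite{eljoin} and automorphisms of solenoids \cite{elsol}.

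Much less is known for non-maximal subgroups, such as those of \cite{mau}. The general results require an ergodicity assumption \cite{ks}, entropy in non-commuting directions \cite{ek}, or an asymmetry of entropy \cite{elsym}. To our knowledge, the only semisimple groups for which positive entropy alone was known to suffice are the forms of $\SL_2^k$ and ${\bf PGL}_2^k$, by a theorem of Einsiedler and Lindenstrauss \cite{elnonmax}.

\subsection{Statement of the results}

We remove the maximality assumption for all semisimple groups. Call $A$ \emph{regular} if its centralizer $C_G(A)$ contains no nontrivial unipotent element. A subgroup of $D$ is regular exactly when it contains a matrix with distinct eigenvalues. The groups of \cite{mau} are regular.

\begin{thm}\label{main}
Assume that $G/\Gamma$ is compact or that $A$ is regular. Let $\mu$ be an ergodic $A$-invariant probability measure on $G/\Gamma$. After replacing $\mu$ by $g^{-1}\mu$ and $A$ by $g^{-1}Ag$ for some $g\in G$, there exist a connected $\Q$-subgroup ${\bf F}\subset{\bf G}$ and normal $\Q$-subgroups ${\bf N}\subset{\bf M}$ of ${\bf F}$, both generated over $\C$ by unipotent subgroups, such that:
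\begin{enumerate}
\item $A\subset F$, and $\mu$ is carried by the closed orbit $F\Gamma/\Gamma$, which has finite volume;
\item $\mu$ is invariant under $N^0$;
\item on each $\Q$-irreducible subquotient of the ${\bf F}$-module $\g m/\g n$, the weights of $A$ span a space of dimension at most one;
\item every element of $A$ has zero entropy for the image of $\mu$ in $F/M(F\cap\Gamma)$.
\end{enumerate}
\end{thm}

If ${\bf F}$ is reductive, as it always is when $G/\Gamma$ is compact, the subquotients in (3) are $\Q$-simple factors of ${\bf F}$. Those which contribute entropy are then rank one factors as in (b).

\begin{cor}\label{simple}
In Theorem \ref{main}, assume moreover that ${\bf G}$ is $\Q$-almost simple, that $\dim A\geq2$, and that some element of $A$ has positive entropy. Then either $\mu$ is $G^0$-invariant, or it is carried by a closed orbit $gF\Gamma/\Gamma$, where ${\bf F}$ is a proper $\Q$-subgroup and $A\subset gFg^{-1}$.
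\end{cor}

Returning to orbits, we find that in the following cases the exceptional ones form a set of the smallest possible dimension.

\begin{thm}\label{orbits}
Let $G=\SL(n,\R)$ with $n\geq3$, and let $A$ be a closed connected subgroup of $D$ with $\dim A\geq2$.
\begin{enumerate}
\item Let $\Gamma=\SL(n,\Z)$. Assume that $A$ is Zariski dense in $D$, and that no two distinct positive roots are proportional on $A$. Then every ergodic $A$-invariant probability measure with positive entropy is homogeneous. The set of points with bounded $A$-orbit has Hausdorff dimension $n-1$.
\item Let $n$ be prime, and let $\Gamma$ be the group of norm one units of an order in a central division algebra of degree $n$ over $\Q$. Then Haar measure is the only ergodic $A$-invariant probability measure with positive entropy. The set of points whose $A$-orbit is not dense has Hausdorff dimension $\dim C_G(A)$.
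\end{enumerate}
\end{thm}

The assumptions of (1) hold for almost every subgroup of $D$ of any given dimension at least two. For $A=D$ we recover the theorem of \cite{ekl}, by a proof which uses neither the high entropy nor the low entropy method.

We prove nothing about measures of zero entropy. Non-regular subgroups acting on noncompact quotients are also not covered and, unlike \cite{eltori,elnonmax}, we consider only real groups.

\subsection{A single diagonal element}

Theorem \ref{main} comes from a rigidity property of a single transformation. Let ${\bf F}\subset\SL_r$ be a connected $\Q$-group and $\Gamma$ an arithmetic subgroup. Let $a\in F$ be diagonalizable with positive eigenvalues, and let $U^+$ and $U^-$ be the subgroups of $F$ expanded and contracted by $a$.

Let $\mu$ be an ergodic $a$-invariant probability measure on $F/\Gamma$. We say that $\mu$ is \emph{Zariski dense} if $\mu(gL\Gamma/\Gamma)=0$ whenever ${\bf L}$ is a proper $\Q$-subgroup of ${\bf F}$ and $a\in gLg^{-1}$. Given an $a$-invariant $\sigma$-algebra $\cB$, condition $\mu$ on $\cB$ and take the leafwise measures along $U^\pm$. The Zariski closures of their supports are almost surely equal to fixed subgroups $P^\pm\subset U^\pm$ (Lemma \ref{support}).

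\begin{thm}\label{single}
Assume that $\mu$ is Zariski dense, and that one of the following holds:
\begin{itemize}
\item[(i)] every $\Q$-subgroup of ${\bf F}$ is reductive;
\item[(ii)] the centralizer of $a$ in $F$ contains no nontrivial unipotent element.
\end{itemize}
Then for every $\cB$ there is a normal $\Q$-subgroup ${\bf M}$ of ${\bf F}$, generated over $\C$ by unipotent subgroups, such that
$$P^+=M\cap U^+\quad\text{and}\quad P^-=M\cap U^-.$$
\end{thm}

Section \ref{sketch} outlines the argument. Theorems \ref{single}, \ref{main} and \ref{orbits} are proved in Sections \ref{psingle}, \ref{pmain} and \ref{porbits} respectively.

\section{Sketch of proof of Theorem \ref{main}}\label{sketch}

\subsection{Rationality of the supports}

We encode $P^\pm$ by a subspace $E$ of a rational representation, and attach to $x=g\Gamma$ the subspace $s(x)=g^{-1}E$. The part of $s(x)$ coming from $P^+$ can be read, with exponentially small error, from the next $n$ steps of finitely many typical points on the unstable leaf of $x$. This leaf already sees a proportion $e^{-o(n)}$ of all possible futures. So $s$ takes only $e^{o(n)}$ values at precision $e^{-n}$ (Lemma \ref{few}).

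Hence many returns of $x$ along $P^\pm$ nearly preserve $s(x)$ (Lemma \ref{returns}). The corresponding elements of $\Gamma$ generate a rational matrix algebra of small height. This algebra nearly preserves $s(x)$ and nearly contains $\Ad(g^{-1})\g p^\pm$ (Lemma \ref{approx}). By comparing the algebras obtained at consecutive scales, we make both statements exact (Lemma \ref{exact}). This is where (i) or (ii) is used. Poincar\'e recurrence then gives the normal subgroup ${\bf M}$.

\subsection{From supports to invariance}

Suppose for simplicity that ${\bf F}$ is $\Q$-almost simple, $\dim A\geq2$, and $\mu$ is Zariski dense with positive entropy. By Theorem \ref{single}, $P^\pm=U^\pm$. Take a weight $\alpha$ and a typical $b\in\ker\alpha$, and let $\cB$ be the $\sigma$-algebra of $b$-invariant sets. Conditioning on $\cB$ does not affect the directions expanded by $b$. The conditional supports are therefore nontrivial, so they are again all of $U^\pm$. In particular they contain the direction $\alpha$, which commutes with $b$. This forces $\mu$ to be invariant in that direction.

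The last implication is the argument of Katok and Spatzier \cite{ks}. Two further ideas are taken from \cite{elnonmax}: confronting unipotent recurrence with the arithmetic of $\Gamma$, in the spirit of Bourgain and Lindenstrauss \cite{bl}, and running such an argument conditionally on a factor. The new ingredient is Theorem \ref{single}, which identifies the supports in an arbitrary group.

\section{Proof of Theorem \ref{single}}\label{psingle}

In this section $X=F/\Gamma$ and $\theta(u)=aua^{-1}$. The letters $c,C$ denote positive constants which may change from line to line and do not depend on the large integer $n$. A vector space defined over $\Q$ carries the Euclidean norm of a rational basis. We identify a subspace with its orthogonal projection, which gives a distance on each Grassmannian. Null sets are discarded without mention. Each statement about $U^+$ has a counterpart for $U^-$, obtained by replacing $a$ by $a^{-1}$.

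\subsection{Conditional measures}

The following lemma is well known; compare \cite{mt}.

\begin{lem}\label{recurrence}
Let $a$ act on a finite-dimensional real vector space, diagonalizably and with positive eigenvalues. If $V_x$ is a measurable family of subspaces with $V_{ax}=aV_x$, then $V_x$ is almost surely equal to a fixed $a$-invariant subspace.
\end{lem}
\begin{proof}
The sequence $a^kV_x$ converges to an $a$-invariant subspace. By Poincar\'e recurrence it also accumulates at $V_x$. So $V_{ax}=V_x$, and we conclude by ergodicity.
\end{proof}

By \cite[Proposition 7.44]{pisa}, there is a countable generating partition $\cP$ of finite entropy whose past $\xi=\bigvee_{k\geq0}a^k\cP$ is subordinate to $U^+$. This means that the atom of almost every $x$ is the image of a bounded neighborhood of the identity in $U^+$ under the injective map $u\mapsto ux$.

Let $\nu_x$ be the conditional measures of $\mu$ for $\cB$. A \emph{fibre} is a level set of $x\mapsto\nu_x$. For $j\in\Z$, let $\mu_x^j$ be the conditional measures for $\eta_j=a^j\xi\vee\cB$. The atoms of $\eta_j$ grow with $j$. By recurrence, the atoms of $x$ exhaust the intersection of $U^+x$ with the fibre of $x$. Let $\lambda_x$ be the probability measure on $U^+$ whose image under $u\mapsto ux$ is $\mu^0_x$. Then
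\begin{equation}\label{scaling}
\mu^j_x\text{ is the image of }\lambda_{a^{-j}x}\text{ under }u\mapsto\theta^j(u)x.
\end{equation}

\begin{lem}\label{support}
The Zariski closure of the support of $\lambda_x$ is almost surely a fixed subgroup $P^+\subset U^+$, normalized by $a$. On a set of full measure, if $x$ and $ux$ lie in the same fibre and $u\in U^+$, then $u\in P^+$.
\end{lem}
\begin{proof}
Let $I^d_x$ be the space of polynomials on $U^+$, of degree at most $d$ in exponential coordinates, which vanish $\lambda_x$-almost everywhere. Since $\eta_0=\eta_1\vee\cP$, the measure $\lambda_{ax}$ is proportional to a restriction of $\theta_*\lambda_x$. Hence $I^d_{ax}\supset aI^d_x$, and equality holds because $\mu$ is invariant. By Lemma \ref{recurrence}, the Zariski closure in question is a fixed $\theta$-invariant set $P^+$.

For $\lambda_x$-almost every $u$ we have $\lambda_{ux}=\lambda_xu^{-1}$, so $P^+u^{-1}=P^+$. By Zariski density $P^+(P^+)^{-1}\subset P^+$, and $P^+$ is a group. Finally, if $x$ and $ux$ are in the same fibre, then $\mu^j_x=\mu^j_{ux}$ for large $j$. By \eqref{scaling} this measure is carried by both $P^+x$ and $P^+ux$, so $u\in P^+$.
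\end{proof}

By \eqref{scaling}, $P^+$ is also the Zariski closure of the support of the leafwise measure of $\nu_x$, as in the introduction. We write $B_R\subset P^+$ for the exponential of the ball of radius $R$ in $\g p^+$.

\subsection{Linearization}

\begin{lem}\label{ideal}
Let $J\subset F$ be a real algebraic subgroup normalized by $a$. The subalgebra $\g h$ generated by $\g j\cap\g u^+$ and $\g j\cap\g u^-$ is an ideal of $\g j$. Under {\rm(ii)}, it contains every nilpotent element of $\g j$.
\end{lem}
\begin{proof}
Let $J_0$ be the centralizer of $a$ in $J$. Then $\g j=\g h+\g j_0$ and $\g j_0$ normalizes $\g h$, so $\g h$ is an ideal. Being generated by nilpotent matrices, it is the Lie algebra of an algebraic group ${\bf H}$. We may assume that ${\bf J}$ is connected. Under (ii), $J_0$ is reductive with compact semisimple part. The same holds for ${\bf J}/{\bf H}$, which is a quotient of ${\bf J}_0$. So every unipotent one-parameter subgroup of $J$ has trivial image in ${\bf J}/{\bf H}$.
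\end{proof}

\begin{lem}\label{rep}
There are a $\Q$-representation $W^+$ of ${\bf F}$ and a vector $v^+$, spanning the eigenspace of the smallest eigenvalue of $a$ in $W^+$, with the following property. If $E^+$ is the linear span of $P^+v^+$, the stabilizer of $E^+$ in $U^+$ is $P^+$.
\end{lem}
\begin{proof}
For each eigenvalue $t$ of $a$ in $\R^r$, let $V_t$ be the sum of the eigenspaces with eigenvalue at most $t$. Let $v_0\in W_0=\bigotimes_t\bigwedge^{\dim V_t}\R^r$ be the tensor product of their Pl\"ucker vectors. It spans the lowest eigenspace, and its stabilizer in ${\bf U}^+(\C)$ is trivial. The orbit ${\bf U}^+(\C)v_0$ lies in an affine hyperplane not containing $0$. Orbits of unipotent groups are Zariski closed, so ${\bf P}^+(\C)v_0$ is cut out of this hyperplane by homogeneous polynomials of some common degree $l\geq1$. Take $W^+=W_0^{\otimes l}$ and $v^+=v_0^{\otimes l}$. If $u\in U^+$ and $uv^+\in E^+$, these polynomials vanish at $uv_0$, so $u\in P^+$.
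\end{proof}

Put $W=W^+\oplus W^-\oplus\R^r$ and $E=E^+\oplus E^-\subset W$. The subspace $E$ is $a$-invariant. Choosing a basis of a $\Gamma$-invariant rational lattice in $W$, we regard $F$ as a group of $q\times q$ matrices with $\Gamma\subset{\bf GL}(q,\Z)$.

Cover $X$ by a locally finite family of small balls with boundaries of measure zero. This gives a Borel section $x\mapsto g(x)$ of $F\to X$ which is bounded on compact sets, and such that for almost every $x$ we have $g(ux)=ug(x)$ for all $u$ close to the identity. Define
$$s^\pm(x)=g(x)^{-1}E^\pm,\qquad s(x)=g(x)^{-1}E.$$

\subsection{The map $s$ takes few values}

\begin{lem}\label{few}
There is a relatively compact set $K\subset X$ of positive measure such that, for every fibre $\Omega$, the set $s(K\cap\Omega)$ can be covered by $e^{o(n)}$ balls of radius $e^{-n}$. The bound is uniform in $\Omega$.
\end{lem}
\begin{proof}
It suffices to find a set $K^+$ of measure greater than $1/2$ with this property for $s^+$, and to intersect it with its counterpart for $s^-$.

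Write $v=v^+$ and $k=\dim E^+$. Call $(u_1,\dots,u_k)\in B_R^k$ an \emph{$R$-frame} if
$$\|u_1^{-1}v\wedge\dots\wedge u_k^{-1}v\|\geq1/R.$$
For $Z\subset X$, let $f_{R,Z}(x)$ be the $\lambda_x^{\otimes k}$-measure of the set of $R$-frames such that $u_ix\in Z$ for all $i$. Since $\lambda_x$ is Zariski dense in $P^+$, this number increases to a positive limit as $R\to\infty$ and $Z$ exhausts $X$. Fix $R$ and a compact set $X_0$ such that
\begin{equation}\label{frames}
\mu\{x\in X_0:f_{R,X_0}(x)\geq2/R\}>3/4.
\end{equation}

For $y\in X_0$, let $\tau(y)$ be the first return time to $X_0$, and write $a^{\tau(y)}g(y)=g(a^{\tau(y)}y)\gamma(y)$ with $\gamma(y)\in\Gamma$. Let $\cQ$ be the partition formed by $X\setminus X_0$ and the level sets of $(\tau,\gamma)$. Given $\tau$, there are at most $e^{C\tau}$ possible values of $\gamma$. As $\tau$ is integrable, $\cQ$ has finite entropy. Put $\cR_n=\bigvee_{i=0}^na^{-i}(\cP\vee\cQ)$.

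If $y,y'\in X_0$ lie in the same atom of $\cR_n$, they have the same first return time $n'>n$, and
$$a^{n'}g(y)g(y')^{-1}a^{-n'}=g(a^{n'}y)g(a^{n'}y')^{-1}$$
is bounded. So the components of $g(y)g(y')^{-1}v$ in the eigenspaces of $a$ other than $\R v$ are at most $Ce^{-cn}$. Therefore
\begin{equation}\label{lines}
\dist\bigl(\R g(y)^{-1}v,\ \R g(y')^{-1}v\bigr)\leq Ce^{-cn}.
\end{equation}

Let $h=h_\mu(a\mid\cB)=H_\mu(a^{-1}\cP\mid\eta_0)$. For almost every $y$,
\begin{equation}\label{smb}
\nu_y(\cR_n(y))\geq e^{-nh-o(n)},\qquad\mu^0_y(\cR_n(y))\leq e^{-nh+o(n)}.
\end{equation}
The first estimate is the conditional Shannon--McMillan--Breiman theorem \cite[Appendix B]{dow} for the generator $\cP\vee\cQ$. The second holds because $\cR_n$ refines $\bigvee_{i=1}^na^{-i}\cP$, whose information function given $\eta_0$ is a Birkhoff sum of that of $a^{-1}\cP$.

By Egorov's theorem, \eqref{smb} holds uniformly on a set $X_1\subset X_0$ with $\mu(X_0\setminus X_1)$ as small as we wish. The integral of $f_{R,X_0}-f_{R,X_1}$ is at most $k\mu(X_0\setminus X_1)$. By \eqref{frames}, we can thus arrange that
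$$K^+=\{x\in X_0:f_{R,X_1}(x)\geq1/R\}$$
has measure greater than $1/2$.

Fix a fibre $\Omega$. Let $x\in K^+\cap\Omega$, and let $u\in B_R$ be $\lambda_x$-typical with $ux\in X_1$, so that $ux\in\Omega$ and $\mu^0_{ux}=\mu^0_x$. Define the \emph{label} of $u$ to be the pair $(\cR_n(ux),\gamma)$, where $ug(x)=g(ux)\gamma$. Here $\gamma$ lies in a fixed finite set. By \eqref{smb}, there are at most $e^{nh+o(n)}$ labels for the whole fibre, and each has $\lambda_x$-measure at most $e^{-nh+o(n)}$. So there are at most $e^{knh+o(n)}$ $k$-tuples of labels, and the $R$-frames at any one point $x\in K^+\cap\Omega$ realize at least $e^{knh-o(n)}$ of them.

Since $g(x)^{-1}u^{-1}v=\gamma^{-1}g(ux)^{-1}v$, the label determines the line through this vector up to $Ce^{-cn}$, by \eqref{lines}. For an $R$-frame, these $k$ lines span $s^+(x)$ and are uniformly independent. So if $x$ and $x'$ realize a common $k$-tuple, then $\dist(s^+(x),s^+(x'))\leq Ce^{-cn}$. It follows that a $2Ce^{-cn}$-separated subset of $s^+(K^+\cap\Omega)$ has at most $e^{o(n)}$ elements. Rescaling $n$ gives the lemma.
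\end{proof}

\subsection{Returns along the supports}

For $x\in K$, put
$$\Ret_n(x)=\{u\in P^+:\ ux\in K,\ \dist(s(ux),s(x))\leq e^{-n}\}.$$
At many scales this set is Zariski dense in a uniform way.

\begin{lem}\label{returns}
For every $d$ there is $R$ such that the following holds for almost every $x\in K$. Let $-1\leq t_1<t_2\leq1$. For all large $n$ there is an integer $j\in[t_1n,t_2n]$ such that every polynomial $\varphi$ of degree at most $d$ on $P^+$ satisfies
$$\sup_{\theta^j(B_1)}|\varphi|\ \leq\ R\sup_{\theta^j(B_R)\cap\Ret_n(x)}|\varphi|.$$
\end{lem}
\begin{proof}
All polynomials below have degree at most $d$, and $\|\psi\|=\sup_{B_1}|\psi|$. By Zariski density and compactness of the unit sphere of this norm, there is $R_1$ such that, for $y$ in a set of measure greater than $1/2$,
\begin{equation}\label{goodone}
\lambda_y\{u\in B_{R_1}:|\psi(u)|>\|\psi\|/R_1\}>1/R_1\quad\text{for all }\psi\neq0.
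\end{equation}
Choose $R_2$ such that $\mu\{z:\lambda_z(B_{R_2})<1\}<1/(12R_1)$. Then choose $m\geq1$ so large that
\begin{equation}\label{lipschitz}
|\psi(\theta^{-m}(w)u)-\psi(u)|\leq\|\psi\|/(2R_1)\quad\text{for }u\in B_{R_1},\ w\in B_{R_2}.
\end{equation}
By Markov's inequality, for $y$ in a set of measure at least $3/4$,
\begin{equation}\label{goodtwo}
\lambda_y\{u:\lambda_{a^muy}(B_{R_2})<1\}<1/(3R_1).
\end{equation}
So the set $X_2$ where \eqref{goodone} and \eqref{goodtwo} both hold has positive measure.

Cut the Grassmannian by a cubical grid with cells of diameter $e^{-n}$. Pulling back by $s$ gives a partition of $K$ into sets $\Delta$, and each fibre meets at most $e^{o(n)}$ of them by Lemma \ref{few}. For each $\Delta$ put
$$\Delta_j=\{y:\mu^j_y(\Delta)>0\},\qquad\rho_j(y)=\mu^j_y(\Delta_{j-m}).$$
Up to null sets, $\Delta\subset\Delta_{j-m}\subset\Delta_j=\{\rho_j>0\}$. The conditional expectation of $1_{\Delta_{j-m}}/\rho_j$ given $\eta_j$ is $1_{\Delta_j}$, and $\rho_i$ is $\eta_j$-measurable for $i\geq j$. Let $I$ be the set of integers of $[-n,n]$ in a given class modulo $m$. Conditioning successively on $\eta_j$, for $j\in I$ in increasing order, we get
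$$\int_\Delta\prod_{j\in I}\rho_j^{-1}\,d\mu\leq\mu(\Delta_{\max I})\leq\mu\{y:\nu_y(\Delta)>0\}.$$
Sum over $\Delta$. If $\rho_j(x)$ now refers to the set $\Delta$ containing $x$, this gives
$$\int_K\prod_{j\in I}\rho_j^{-1}\,d\mu\leq e^{o(n)}.$$
By the Borel--Cantelli lemma, $\sum_{|j|\leq n}|\log\rho_j(x)|=o(n)$ for almost every $x\in K$. So $\rho_j(x)>1-1/(3R_1)$ for all but $o(n)$ integers $j\in[-n,n]$. By Birkhoff's theorem, for large $n$ one of these $j$ lies in $[t_1n,t_2n]$ and satisfies $y=a^{-j}x\in X_2$.

Let $\varphi\neq0$ and $\psi=\varphi\circ\theta^j$. By \eqref{scaling}, \eqref{goodone}, \eqref{goodtwo} and the bound on $\rho_j(x)$, there is $u\in B_{R_1}$ with
$$|\psi(u)|>\|\psi\|/R_1,\qquad\lambda_{a^muy}(B_{R_2})=1,\qquad\theta^j(u)x\in\Delta_{j-m}.$$
The last two properties and \eqref{scaling} give $w\in B_{R_2}$ such that $u'=\theta^{-m}(w)u$ satisfies $\theta^j(u')x\in\Delta$. Thus $\theta^j(u')\in\Ret_n(x)$. The element $u'$ is bounded, and $|\psi(u')|\geq\|\psi\|/(2R_1)$ by \eqref{lipschitz}.
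\end{proof}

We shall apply the lemma coordinatewise to vector-valued polynomials, whose degree is bounded in terms of $q$.

\begin{lem}\label{both}
Both $P^+$ and $P^-$ preserve $E$.
\end{lem}
\begin{proof}
Let $\omega$ be a Pl\"ucker vector of $E$, and let $\varphi(u)$ be the component of $u^{-1}\omega$ orthogonal to $\omega$. Apply Lemma \ref{returns} at a typical $x\in K$, with $[t_1,t_2]=[-2\epsilon,-\epsilon]$. For large $n$ the elements $u\in\theta^j(B_R)$ are close to the identity, so $s(ux)=g(x)^{-1}u^{-1}E$. Hence $\|\varphi\|\leq Ce^{-n}$ on $\theta^j(B_R)\cap\Ret_n(x)$, and
$$\sup_{B_1}\|\varphi\|\leq Ce^{C\epsilon n}\sup_{\theta^j(B_1)}\|\varphi\|\leq Ce^{(C\epsilon-1)n},$$
with $C$ independent of $\epsilon$. Taking $\epsilon$ small and $n\to\infty$, we get $\varphi=0$ on $P^+$. The same argument applies to $P^-$.
\end{proof}

For a subspace $s'\subset W$, put $\g j(s')=\{Y\in\g f:Ys'\subset s'\}$. By Lemmas \ref{rep} and \ref{both},
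\begin{equation}\label{stabilizer}
\g j(E)\cap\g u^\pm=\g p^\pm.
\end{equation}
Let $\g h$ be the Lie algebra generated by $\g p^+$ and $\g p^-$. By Lemma \ref{ideal}, it is an ideal of $\g j(E)$.

\subsection{Rational approximations}

Fix $x\in K$ satisfying Lemma \ref{returns} for both signs. Write $g=g(x)$, $s=s(x)$ and $\g h_x=\Ad(g^{-1})\g h$. Let $\cA(n,T)$ be the unital subalgebra of $M_q(\R)$ generated by
$$\{\gamma\in\Gamma:\ \|\gamma\|\leq e^T,\ \dist(\gamma s,s)\leq e^{-n}\}.$$
It is a rational subspace, increasing in $T$ and decreasing in $n$. The \emph{height} of a rational subspace is the least common denominator of the entries of its orthogonal projection. For subspaces $\g h'\subset\g f$, $\cA\subset M_q(\R)$ and $s'\subset W$, put
\begin{align*}
\delta_1(\g h',\cA)&=\max\{\dist(Y,\cA):Y\in\g h',\ \|Y\|\leq1\},\\
\delta_2(\cA,s')&=\max\{\dist(Zw,s'):Z\in\cA,\ w\in s',\ \|Z\|\leq1,\ \|w\|\leq1\}.
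\end{align*}

\begin{lem}\label{approx}
There are $c_0,C_0>0$ such that for every $\epsilon\in(0,1)$ and all large $n$, with $T=\epsilon n$ and $\cA=\cA(n,T)$:
\begin{enumerate}
\item the height of $\cA$ is at most $e^{C_0T}$;
\item $\delta_2(\cA,s)\leq e^{C_0T-n}$;
\item $\delta_1(\g h_x,\cA)\leq e^{-c_0T}$.
\end{enumerate}
\end{lem}
\begin{proof}
The constants below do not depend on $\epsilon$. The algebra $\cA$ has a basis of words of length at most $q^2$ in its generators. These are integer matrices of norm at most $e^{CT}$, which gives (1). Each of them sends the unit ball of $s$ within $e^{CT-n}$ of $s$. By Cramer's rule, a unit vector of $\cA$ has coordinates at most $e^{CT}$ in this basis. This gives (2).

For (3), apply Lemma \ref{returns} with $j\in[\kappa T,2\kappa T]$, where $\kappa>0$ is a small constant. Let $u\in\theta^j(B_R)\cap\Ret_n(x)$, and write $ug=g(ux)\gamma$. If $\kappa$ is small enough, $\|\gamma\|\leq e^T$ for large $n$. Since $uE=E$, we have $\gamma s=s(ux)$. So $\gamma$ is one of the generators of $\cA$.

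Let $F$ act on $M_q(\R)$ by left multiplication, and let $\omega$ be a unit Pl\"ucker vector of $\cA$. The element $\gamma$ acts as an automorphism of the lattice $\cA\cap M_q(\Z)$, so $\gamma\omega=\pm\omega$. Hence
$$\|ug\omega\|=\|g(ux)\omega\|\leq C.$$
By Lemma \ref{returns}, the polynomial map $u\mapsto\theta^j(u)g\omega$ is bounded on $B_1$, and so is its derivative at the identity. Therefore $\|Y\cdot\omega\|\leq Ce^{-cT}$ for every unit vector $Y\in\Ad(g^{-1})\g p^+$, where the dot denotes the action of the Lie algebra.

If $(Z_i)$ is an orthonormal basis of $\cA$, then $\|Y\cdot\omega\|^2\geq\sum_i\dist(YZ_i,\cA)^2$. Taking $Z_1$ proportional to the identity, we get $\dist(Y,\cA)\leq Ce^{-cT}$. The same holds for $\g p^-$. Finally, $\cA$ is closed under commutators, and $\g h_x$ has a fixed basis of iterated commutators of such vectors $Y$. This gives (3).
\end{proof}

\subsection{From approximate to exact}

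We use a form of Liouville's inequality. By the Tarski--Seidenberg theorem, any set or function defined by a first order formula over $\R$ with rational coefficients is semialgebraic over $\Q$.

\begin{lem}\label{gap}
Let $f$ be a real function on a Grassmannian which is semialgebraic over $\Q$. There is $C$ such that, for every rational subspace $V$ of height $H$, either $f(V)=0$ or $|f(V)|\geq(2H)^{-C}$.
\end{lem}
\begin{proof}
The graph of $f$ is defined by sign conditions on finitely many integer polynomials $p_i(V,t)$. It meets $\{V\}\times\R$ in one point, so $f(V)$ is a root of some $p_i(V,\cdot)$ which is not identically zero. After clearing denominators, this polynomial has integer coefficients bounded by a fixed power of $2H$. The bound on its nonzero roots follows.
\end{proof}

Recall that a Lie algebra is \emph{perfect} if it equals its derived algebra.

\begin{lem}\label{family}
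There is a compact set $\cY$ of pairs of subspaces $(\g h',s')$, semialgebraic over $\Q$ and containing $(\g h_x,s)$, with the following properties.
\begin{enumerate}
\item If $(\g h',s')\in\cY$, then $\g h'$ is an ideal of $\g j(s')$ and is generated as a Lie algebra by nilpotent matrices. It is perfect if and only if $\g h$ is.
\item Assume that {\rm(ii)} holds or that $\g h$ is perfect. If $(\g h',s')$ and $(\g h'',s'')$ belong to $\cY$ and $\g h''\subset\g j(s')$, then $\g h''=\g h'$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider the pairs with the same dimensions as $(\g h_x,s)$ which satisfy (1). Under (ii), require also that $\g h'$ contain all nilpotent elements of $\g j(s')$. These are first order conditions with rational coefficients, since the number of generators and the length of the commutators can be bounded by $\dim\g f$. By Lemma \ref{ideal}, they hold for $(\g h_x,s)$.

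The resulting set is a finite union of sets given by rational polynomial equations and strict inequalities $p_i>0$. Take one which contains $(\g h_x,s)$, and replace its inequalities by $p_i\geq t$ for a small rational $t>0$. Intersect with a small closed ball with rational center and radius which contains $(\g h_x,s)$. This defines $\cY$.

Under (ii), the inclusion $\g h''\subset\g j(s')$ gives $\g h''\subset\g h'$, and the dimensions agree. Now assume that $\g h$ is perfect, and let $\delta=\dist(\g h',\g h'')$. As $\g h''$ is close to $\g h_x$, each of its unit vectors is a sum of boundedly many commutators $[Y,Z]$ of bounded vectors of $\g h''$. Let $Y_1,Z_1$ be the components of $Y,Z$ orthogonal to $\g h'$. They lie in $\g j(s')$ and have norm at most $C\delta$. Since $\g h'$ is an ideal of $\g j(s')$, we have $[Y,Z]\equiv[Y_1,Z_1]$ modulo $\g h'$. Hence $\delta\leq C\delta^2$, and $\delta=0$ if the ball was chosen small enough.
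\end{proof}

\begin{lem}\label{exact}
There is a rational subspace $V$ of $\g f$ with $\g h_x\subset V\subset\g j(s)$.
\end{lem}
\begin{proof}
The functions
$$f_1(\cA)=\min_{(\g h',s')\in\cY}\bigl(\delta_1(\g h',\cA)+\delta_2(\cA,s')\bigr),\qquad f_2(\cA)=\min_{(\g h',s')\in\cY}\delta_2(\cA,s')$$
are semialgebraic over $\Q$. By Lemmas \ref{approx} and \ref{gap}, there is $C_1$ such that their values at the algebras $\cA(n,T)$ of Lemma \ref{approx} are either zero or at least $e^{-C_1T}$. Fix $\Lambda\geq2$ with $c_0\Lambda>C_1$, and $\epsilon\in(0,1)$ with $(C_0+C_1)\epsilon<1$. Let $n$ be large.

Put $\cA_n=\cA(n,\epsilon n)$. Then $f_2(\cA_n)\leq e^{(C_0\epsilon-1)n}<e^{-C_1\epsilon n}$, so $f_2(\cA_n)=0$. Thus
\begin{equation}\label{upper}
\g f\cap\cA_n\subset\g j(s'_n)\quad\text{for some }(\g h'_n,s'_n)\in\cY.
\end{equation}

Among the nested algebras $\cA(n,\Lambda^{-i}\epsilon n)$, $0\leq i\leq q^2$, two consecutive ones coincide. Call this algebra $\cA_n^*=\cA(n,T)=\cA(n,\Lambda T)$. Here $T\leq\epsilon n/2$, and $T/n$ takes finitely many values. Using Lemma \ref{approx} for both $T$ and $\Lambda T$, we get
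$$f_1(\cA^*_n)\leq e^{-c_0\Lambda T}+e^{C_0T-n}<e^{-C_1T}.$$
So $f_1(\cA_n^*)=0$, and
\begin{equation}\label{lower}
\g h_n\subset\g f\cap\cA_n^*\subset\g j(s_n)\quad\text{for some }(\g h_n,s_n)\in\cY.
\end{equation}

Suppose that (i) holds. The subspace $\g l=\g f\cap\cA_n^*$ is the Lie algebra of the $\Q$-subgroup formed by the elements of ${\bf F}$ lying in $\cA_n^*\otimes\C$, and this group is reductive. By \eqref{lower}, $\g h_n$ is an ideal of $\g l$ generated by nilpotent matrices. So it is an ideal of the semisimple algebra $[\g l,\g l]$, and it is perfect. Hence $\g h$ is perfect. Part (2) of Lemma \ref{family} therefore applies under either hypothesis.

Both $\cA_n^*$ and $\cA^*_{n+1}$ are contained in $\cA_n$. By \eqref{upper} and \eqref{lower}, $\g h_n$ and $\g h_{n+1}$ lie in $\g j(s'_n)$, so both are equal to $\g h'_n$. Thus $\g h_n$ is a fixed subalgebra $\g h_\infty$ for $n\geq n_0$. The rational subspace
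$$V=\g f\cap\bigcap_{n\geq n_0}\cA_n$$
contains $\g h_\infty$. It lies in $\g j(s)$ because $\delta_2(\cA_n,s)\to0$. One more use of Lemma \ref{family} gives $\g h_\infty=\g h_x$.
\end{proof}

\subsection{End of the proof}

For $g\in F$, let $\g m(g)$ be the smallest rational subspace of $\g f$ containing $\Ad(g^{-1})\g h$. The subspace $V_x=\Ad(g)\g m(g)$ depends only on $x=g\Gamma$, and $V_{ax}=\Ad(a)V_x$. By Lemma \ref{recurrence}, it is almost surely a fixed $a$-invariant subspace $V_*$. Lemma \ref{exact} holds on a set of positive measure, so
$$\g h\subset V_*\subset\g j(E).$$

There are countably many rational subspaces, so $\g m(g(x))$ takes some value $\g m$ on a set of positive measure. Let ${\bf L}$ be the stabilizer of $\g m$ in ${\bf F}$, and choose $g_0$ with $\Ad(g_0)\g m=V_*$. This set of positive measure lies in $g_0L\Gamma/\Gamma$, and $a\in g_0Lg_0^{-1}$. Since $\mu$ is Zariski dense, ${\bf L}={\bf F}$. Hence $\g m=V_*$ is a rational ideal.

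The complexification of $\g m$ is spanned by the conjugates, under the automorphisms of $\C$, of one subalgebra $\Ad(g^{-1})\g h\otimes\C$. So it is generated by nilpotent matrices, and $\g m$ is the Lie algebra of a normal $\Q$-subgroup ${\bf M}$ generated by unipotent subgroups. Finally, $\g m\cap\g u^\pm=\g p^\pm$ by \eqref{stabilizer}. This proves Theorem \ref{single}.

\section{Proof of Theorem \ref{main}}\label{pmain}

\subsection{The group ${\bf F}$}

Choose a $\Q$-subgroup ${\bf F}$ of minimal dimension such that, for some $g\in G$, we have $A\subset gFg^{-1}$ and $\mu(gF\Gamma/\Gamma)>0$. Changing $g$, we may assume that ${\bf F}$ is connected. By ergodicity the orbit has full measure. We translate $\mu$ and conjugate $A$ so that $g$ is the identity. From now on $\Gamma$ stands for $F\cap\Gamma$, and $X=F/\Gamma$.

Let $\chi$ be a $\Q$-character of ${\bf F}$. Then $\chi^2$ is trivial on $\Gamma$ and defines a function on $X$. Recurrence gives $\chi(A)=1$, and ergodicity shows that this function is almost surely constant. By minimality, $\chi$ is trivial. So $X$ has finite volume \cite{bhc}, and the orbit is closed. This is (1).

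Call $a\in A$ \emph{generic} if it is ergodic for $\mu$ and generates a group with the same Zariski closure as $A$. Almost every element is generic, by the theorem of Pugh and Shub on ergodic elements \cite{ps}. For generic $a$, the measure $\mu$ is Zariski dense by the choice of ${\bf F}$. If the original quotient is compact, ${\bf G}(\Q)$ has no nontrivial unipotent element \cite{bhc}, so (i) holds. If $A$ is regular, (ii) holds. Thus Theorem \ref{single} applies to every generic element.

\subsection{The group ${\bf M}$}

A \emph{coarse weight} is an open half-line $\alpha\subset\g a^*$ containing a weight of $\g a$ on $\g f$. The sum of the corresponding weight spaces is the Lie algebra of a unipotent group $U_\alpha$. We use the product structure theorem of Einsiedler and Katok \cite{ek}, \cite[Section 8]{pisa}. It states that, for generic $a$, the leafwise measure of $\mu$ on $U^+$ is the product, in a suitable order, of its leafwise measures on the groups $U_\alpha\subset U^+$.

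Take $\cB$ trivial. By the product structure, the Zariski closure $P_\alpha$ of the support of the leafwise measure on $U_\alpha\subset U^\pm$ is $P^\pm\cap U_\alpha$. Since $A$ normalizes $P^\pm$, the algebra $\g p^\pm$ is the sum of these $\g p_\alpha$. Let ${\bf M}$ be given by Theorem \ref{single} for one generic element. Then
\begin{equation}\label{defm}
\g m\cap\g u_\alpha=\g p_\alpha\quad\text{for every coarse weight }\alpha.
\end{equation}

In particular $P^+\subset M$ for every generic $a$. So the factor map $X\to F/M\Gamma$ is almost surely constant on the atoms of $\xi$. The corresponding $\sigma$-algebra is invariant, hence lies in $\bigcap_ja^j\xi$, which is the Pinsker algebra of $a$. Thus generic elements have zero entropy on the factor.

The image of $\Gamma$ in $F/M$ is discrete, so this factor is again a homogeneous space. The entropy of an element of $A$ is then a sum of contributions of the coarse weights, each proportional to the positive part of the weight (see \cite{pisa} and \cite[Sections 1 and 2]{elsym}). It is therefore continuous on $A$, and (4) follows.

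\subsection{Conditioning on a wall}

\begin{lem}\label{wall}
Let $\ell\subset\g a^*$ be a line containing a coarse weight. There is a normal $\Q$-subgroup ${\bf M}_\ell$ of ${\bf F}$ such that:
\begin{enumerate}
\item $P_\beta\subset M_\ell$ for every coarse weight $\beta\not\subset\ell$;
\item $\mu$ is invariant under $M_\ell\cap U_\alpha$ for every coarse weight $\alpha\subset\ell$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $b\in A$ such that the weights vanishing on $\log b$ are exactly those in $\ell$. Choose a generic $a$ so close to $b$ that the other weights have the same sign on $\log a$ and $\log b$. Then $U^+=U'\rtimes U_0$, where $U'$ is the subgroup expanded by $b$. The group $U_0$ commutes with $b$, and is either trivial or equal to $U_\alpha$ for some $\alpha\subset\ell$.

Let $\cB$ be the $\sigma$-algebra of $b$-invariant sets, so that the $\nu_x$ are the ergodic components of $\mu$ for $b$. Let ${\bf M}_\ell$ be given by Theorem \ref{single} for $a$ and $\cB$. We treat the coarse weights in $U^+$; the others are symmetric.

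For $x$ in a set $X'$ of full measure, the averages $\frac1k\sum_{i<k}\delta_{b^{-i}x}$ converge to $\nu_x$. For $u'\in U'$ and $u_0\in U_0$, we have $b^{-i}u'u_0x=(b^{-i}u'b^i)u_0b^{-i}x$, and the first factor tends to the identity. Hence
\begin{equation}\label{hopf}
\nu_{u'u_0x}=u_0\nu_x\quad\text{whenever }x,\ u'u_0x\in X'.
\end{equation}

Let $U_\beta\subset U'$. For typical $x$, and $u$ typical for the leafwise measure on $U_\beta$, the points $x$ and $ux$ lie in the same fibre by \eqref{hopf}. Lemma \ref{support} gives $u\in M_\ell\cap U^+$. This proves (1).

Let $S_x$ be the stabilizer of $\nu_x$ in $U_0$. It is a closed subgroup, and $S_{ax}=aS_xa^{-1}$. By Lemma \ref{recurrence}, its identity component is a fixed group $S_0$ normalized by $a$. If $S_x\neq S_0$, the distance from the identity to $S_{a^{-k}x}\setminus S_0$ is positive and tends to zero, which contradicts recurrence. So $S_x=S_0$ almost surely, and $\mu$ is $S_0$-invariant.

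For $\lambda_x$-almost every $u=u'u_0$ we have $\nu_{ux}=\nu_x$, so $u_0\in S_0$ by \eqref{hopf}. The connected unipotent group $U'S_0$ is Zariski closed, so it contains the Zariski closure $M_\ell\cap U^+$ of the support of $\lambda_x$. Thus $M_\ell\cap U_0\subset S_0$, which proves (2).
\end{proof}

\subsection{The group ${\bf N}$}

Put $\g n_1=\g m\cap\bigcap_\ell\g m_\ell$. This is the Lie algebra of a normal $\Q$-subgroup. Let $\g s$ be the subalgebra generated by all the $\g n_1\cap\g u_\alpha$, and let $S$ be the corresponding connected subgroup. It is closed, unimodular and generated by unipotent elements. By Lemma \ref{wall}, $\mu$ is $S$-invariant.

By Lemma \ref{ideal}, $\g s$ is an ideal of $\g n_1$. It is also an ideal of $\g f$. Under (i), this is because $\g f$ is reductive. Under (ii), it is because $\g s$ is generated by all the nilpotent elements of $\g n_1$.

Let ${\bf N}$ be the smallest $\Q$-subgroup containing $S$. It is generated by the conjugates of the Zariski closure of $S$ under the automorphisms of $\C$. So it is normal in ${\bf F}$ and generated by unipotent subgroups, and $\g s\subset\g n\subset\g n_1$. By \cite{rat} and \cite[Proposition 3.2]{shah}, the closure of $S\Gamma$ is $N^0\Gamma$.

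Lift $\mu$ to a right $\Gamma$-invariant Radon measure $\tilde\mu$ on $F$. For a closed normal unimodular subgroup, left and right invariance of $\tilde\mu$ are equivalent, since both say that the conditional measures on the cosets are Haar measures. So $\tilde\mu$ is right invariant under $S$, hence under the closure of $S\Gamma$, hence under $N^0$. It is therefore left invariant under $N^0$. This is (2).

The group $A$ acts trivially on $\g n_1/\g n$. The module $\g m/\g n_1$ embeds in $\bigoplus_\ell\g m/(\g m\cap\g m_\ell)$. By \eqref{defm} and Lemma \ref{wall}, the weights on the summand indexed by $\ell$ lie in $\ell$. This gives (3), and Theorem \ref{main} is proved.

\subsection{Proof of Corollary \ref{simple}}

Suppose that ${\bf F}={\bf G}$. By (4) and positivity of entropy, ${\bf M}$ is nontrivial, so ${\bf M}={\bf G}$. The module $\g g$ is $\Q$-irreducible, and its weights span $\g a^*$, which has dimension at least two. By (3), ${\bf N}={\bf G}$, and (2) concludes the proof.

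\section{Proof of Theorem \ref{orbits}}\label{porbits}

We pass from measures to dimension as in \cite[Sections 9 and 10]{ekl}.

\begin{lem}\label{dimension}
Let $Y\subset G/\Gamma$ be compact and $A$-invariant. If all elements of $A$ have zero entropy for all ergodic $A$-invariant probability measures on $Y$, then $Y$ has Hausdorff dimension at most $\dim C_G(A)$.
\end{lem}
\begin{proof}
Choose $a\in A$ with the same centralizer as $A$, and let $\nu$ be an $a$-invariant probability measure on $Y$. The averages of $\nu$ over large boxes in $A$ have the same entropy for $a$, and they accumulate at an $A$-invariant measure. Entropy is upper semicontinuous on $Y$ \cite[Section 9]{ekl}, so $h_\nu(a)=0$. By the variational principle, $a$ has zero topological entropy on $Y$.

Hence $Y$ is covered by $e^{o(k)}$ Bowen balls of a small fixed radius for the times $-k,\dots,k$. Each of them lies within $Ce^{-ck}$ of a bounded piece of a $C_G(A)$-orbit. The bound follows.
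\end{proof}

\subsection{Part (1)}

The group $A$ is regular. Let $\mu$ be ergodic with positive entropy, and apply Theorem \ref{main}. The group ${\bf F}$ contains a conjugate of $D$ and has no nontrivial $\Q$-character. We recall the description of such groups; compare \cite{lw}.

The determinant on a proper nonzero invariant rational subspace would be a nontrivial $\Q$-character, so ${\bf F}$ is irreducible on $\Q^n$. It is therefore reductive and, containing a maximal torus, it is conjugate to a full block diagonal subgroup of $\SL_n$. Its commutant in $M_n(\Q)$ is commutative, so by Schur's lemma it is a number field $k$. Hence the derived group of ${\bf F}$ is ${\bf F}'=\operatorname{Res}_{k/\Q}\SL_m$, with $n=m[k:\Q]$.

The group ${\bf M}$ is nontrivial, normal and generated by unipotent subgroups. So $m\geq2$ and ${\bf M}={\bf F}'$. Since $n\geq3$, at least two distinct positive roots occur in $\g f'$, and they are not proportional on $A$. By (3), ${\bf N}={\bf F}'$, and $\mu$ is invariant under the connected group $F'$. The image of $\mu$ in the compact abelian group $F/F'(F\cap\Gamma)$ is ergodic for a group of translations, so it is the Haar measure on a coset of a closed subgroup. Hence $\mu$ is homogeneous.

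The orbits of $F'$ in $F\Gamma/\Gamma$ are closed and noncompact, so $\mu$ does not have compact support. Thus Lemma \ref{dimension} applies to every compact invariant set. The points with bounded orbit form a countable union of such sets, which gives the upper bound $n-1$. A compact $D$-orbit gives the lower bound.

\subsection{Part (2)}

Here ${\bf G}$ is the norm one group of the division algebra, and $G/\Gamma$ is compact. A maximal $\Q$-torus of ${\bf G}$ is the norm one torus of a field of prime degree $n$. The Galois group permutes the embeddings of this field transitively, so it contains an $n$-cycle. By irreducibility of the cyclotomic polynomial, the torus has no proper nontrivial $\Q$-subtorus. So a nontrivial semisimple $\Q$-subgroup contains a maximal torus. It is then block diagonal over $\C$ and, being semisimple, is equal to ${\bf G}$.

Hence every proper connected $\Q$-subgroup is a torus, and its closed orbits carry no entropy. By Corollary \ref{simple}, Haar measure is the only ergodic measure with positive entropy.

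For a nonempty open set $O$, the set $\{x:Ax\cap O=\emptyset\}$ is compact, invariant and proper, so Lemma \ref{dimension} applies to it. Letting $O$ run over a countable base gives the upper bound. Conversely, if $Dx$ is compact, no point of $C_G(A)x$ has a dense $A$-orbit. This gives the lower bound.

\end{document}
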